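# Diagonal quadratic equations in four dense variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite colouring of the positive integers contains a monochromatic solution of $x^2+y^2+z^2=w^2$. More generally, Rado's criterion and Roth's theorem hold over the squares in four variables; five were previously needed. We also prove that every large $n$ is a sum of at most four squares with no prime factor above $n^\varepsilon$. These results follow from a bound for weighted solution counts in terms of the Gowers $U^3$ norm, obtained by a smoothing and sieve argument resembling that of Helfgott and de Roton.

## 1. Introduction

Fix nonzero integers $c_1,\dots,c_4$ and put
$$Q(x)=c_1x_1^2+\dots+c_4x_4^2,\qquad \Delta=c_1c_2c_3c_4,\qquad [N]=\{1,\dots,N\}.$$

### Previous results

Consider $\sum_{i\le s}c_ix_i^2=0$ with $s\ge5$. Browning and Prendiville [BP] found nontrivial solutions in every dense set when $\sum c_i=0$. Chow, Lindqvist and Prendiville [CLP] proved that the equation is partition regular exactly when some nonempty set of coefficients sums to zero, and Prendiville [Pr] counted the monochromatic solutions. Recent accounts [CPV, LMM] still record five variables as the threshold. These arguments use the $L^p$ restriction estimate for the squares, which fails at $p=4$.

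For $s=4$, to my knowledge, only special equations had been treated, such as those satisfying Lefmann's criterion [Le], which forces $\Delta$ to be a square. For Pythagorean triples it is known that any two of the variables can be given the same colour [FKM].

For Lagrange's theorem with smooth variables, Blomer, Brüdern and Dietmann [BBD] represented every large $n$ using only primes up to $n^{365/1184+\varepsilon}$. They reached $n^\varepsilon$ when only two of the four variables are restricted. Harcos [Ha] treated almost all $n$.

### New results

Let $\mathcal L=\log N$ if $\Delta$ is a square, and $\mathcal L=1$ otherwise. The equation $Q(x)=0$ has $O(N^2\mathcal L)$ solutions in $[N]^4$, so the next two bounds have the best possible order.

**Theorem 1.** Suppose that some nonempty set of the $c_i$ sums to zero. For $N$ large in terms of $Q$ and $r$, every $r$-colouring of $[N]$ has $\gg_{Q,r}N^2\mathcal L$ monochromatic solutions of $Q(x)=0$ with distinct coordinates.

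The hypothesis is necessary, by Rado's theorem for linear equations. Together with [CLP], this characterises partition regularity for all $s\geq4$.

**Theorem 2.** Suppose that $c_1+\dots+c_4=0$. For $N$ large in terms of $Q$ and $\delta>0$, every $A\subset[N]$ with $|A|\ge\delta N$ contains $\gg_{Q,\delta}N^2\mathcal L$ solutions of $Q(x)=0$ with distinct coordinates.

This applies, for example, to $x^2+y^2+z^2=3w^2$. Write $P^+(m)$ for the largest prime factor of $m$, $\rho$ for Dickman's function and $\sigma$ for the sum of divisors.

**Theorem 3.** Fix $u\ge1$. Let $n\to\infty$ with $4\nmid n$, and put $N=\lfloor\sqrt n\rfloor$. Then
$$\#\{x\in\mathbb N^4:\ x_1^2+\dots+x_4^2=n,\ P^+(x_1x_2x_3x_4)\le N^{1/u}\}\sim\tfrac12\rho(u)^4\sigma(n).$$
For each $\varepsilon>0$, every large integer $n$ is therefore a sum of at most four positive squares with no prime factor above $n^\varepsilon$.

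We extend functions on $[N]$ by zero to $\mathbb Q$. With $\mathcal C$ denoting complex conjugation, put
$$\|f\|_{U^3}^8=N^{-4}\sum_{x\in\mathbb Z,\,h\in\mathbb Z^3}\ \prod_{\omega\in\{0,1\}^3}\mathcal C^{|\omega|}f(x+\omega\cdot h),$$
$$\Lambda_n(f_1,\dots,f_4)=\sum_{x\in[N]^4,\ Q(x)=n}\prod_i f_i(x_i),\qquad
\mathfrak S=\exp\sum_{2<p\le N,\ p\mid n}\frac1p\Big(\frac\Delta p\Big).$$
For $n=0$ we have $\mathfrak S\asymp\mathcal L$. We abbreviate $\Lambda_n(f,f,f,f)$ to $\Lambda_n(f)$.

**Theorem 4.** Suppose that $n=0$, or that none of the numbers $-c_ic_j$ is a square. Then $\Lambda_n(1)\ll_Q\mathfrak SN^2$. Moreover, for each $\varepsilon>0$ there are $\delta>0$ and $N_0$, depending only on $Q$ and $\varepsilon$, such that
$$|\Lambda_n(f_1,\dots,f_4)|\le\varepsilon\,\mathfrak SN^2$$
whenever $N\ge N_0$, $|f_i|\le1$ and $\min_i\|f_i\|_{U^3}\le\delta$.

The proofs give no explicit bounds, and they do not cover three variables.

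### Method

Helfgott and de Roton [HR] smooth a function in a way that essentially preserves its solution count, and then expand the $\ell^2$ norm of the smoothed function. The averaging dilutes the diagonal term, which was originally too large. The off-diagonal terms need only an upper-bound sieve.

Our argument has a similar shape, with the averaging taken over rational isometries of $c_1x_1^2+c_2x_2^2$ rather than translations by a Bohr set. These isometries preserve the count exactly. An enveloping sieve replaces the other two variables, and each off-diagonal term becomes a sum over four linear forms, which the $U^3$ norm controls.

The use of small prime factors is related to the Daboussi–Kátai argument as developed by Frantzikinakis and Host [FH], and to Erdős's multiplication table argument. Applying Cauchy–Schwarz on a thin support is a device of Hooley. Our majorant combines Erdős's treatment of divisor sums [Er] with the Selberg enveloping sieve [Ra, GT1], in the spirit of Matthiesen [Ma]. Sections 6 and 7 are a limiting form of the Green–Tao arithmetic regularity method; compare [CPV].

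## 2. Notation and quoted results

Implied constants may depend on $Q$, but never on $n$. The notation $o(1)$ refers to $N\to\infty$ with auxiliary parameters fixed.

A *quadratic algebra* $K=\mathbb Q[\theta]/(\theta^2-d)$, with $d\ne0$, is either a field or $\mathbb Q\times\mathbb Q$. We call the latter the *split case*. Write $\mathcal O\cong\mathbb Z^2$ for the maximal order, $\operatorname{Nm}z=z\bar z$ for the norm, and $|z|$ for the larger absolute value of the two images of $z$ in $\mathbb C$. Put $\mathcal O_p=\mathcal O\otimes\mathbb Z_p$ and $\widehat{\mathcal O}=\prod_p\mathcal O_p$. For a set $S$ of primes, $\langle S\rangle$ is the set of positive integers composed of primes in $S$.

We write $\mathbb E\phi$ for the mean of a periodic function. If $|\phi|\le1$ has period $M\le N$ on $\mathbb Z^t$, and $\Omega$ is convex of diameter $O(N)$, then
$$\sum_{z\in\Omega\cap\mathbb Z^t}\phi(z)=\operatorname{vol}(\Omega)\,\mathbb E\phi+O(MN^{t-1}).\tag{1}$$

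Besides classical number theory, we use the following results. All nilmanifolds $G/\Gamma$ have $G$ connected and simply connected.

**(A) Generalised von Neumann theorem** [GT3, Prop. 7.1]. Let $L_1,\dots,L_4$ be fixed, pairwise independent integer linear forms on $\mathbb Z^2$. If $g_j:[N]\to\mathbb C$ satisfy $|g_j|\le1$ and $\|g_1\|_{U^3}=o(1)$, then $\sum_z\prod_jg_j(L_jz)=o(N^2)$. Passing to a sublattice extends this to rational forms.

**(B) Inverse theorem** [GT2; GT3, Prop. 8.4]. If $f:[N]\to[-1,1]$ has $\|f\|_{U^3}\ge\delta$, then $|\mathbb E_{x\in[N]}f(x)\Phi(a^xy)|\gg_\delta1$ for some $a\in G$ and $y\in G/\Gamma$. Here $G/\Gamma$ belongs to a finite list, depending on $\delta$, of nilmanifolds of step at most two. Also $|\Phi|\le1$, and $\Phi$ has Lipschitz constant $O_\delta(1)$.

**(C) Equidistribution** [GT4, Thm 8.6, in the equal-sides case proved in §3 of the erratum]. Fix a filtered nilmanifold, $t$ and $\delta$. Suppose a polynomial sequence $g:\mathbb Z^t\to G$ is not $\delta$-equidistributed on $[L]^t$. Then there is a nontrivial horizontal character $\eta$, from a fixed finite list, such that for each $\mathbf j\neq0$ the coefficient of $\binom{\mathbf m}{\mathbf j}$ in $\eta(g(\mathbf m))$ is within $O(L^{-|\mathbf j|})$ of an integer.

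**(D) Vinogradov's lemma** [GT4, erratum, §2]. Suppose a real polynomial $h$ of bounded degree is within $\varepsilon<\delta/10$ of an integer on a proportion $\delta$ of $[L]^t$. Then for some integer $1\le q\ll_\delta1$, the coefficient of $\binom{\mathbf m}{\mathbf j}$ in $qh$ is within $O_\delta(\varepsilon L^{-|\mathbf j|})$ of an integer for each $\mathbf j\ne0$.

**(E) Smooth values of linear forms** [La]. Fix $u\ge1$ and pairwise independent integer linear forms $L_1,\dots,L_s$ on $\mathbb Z^t$. Let $\Omega\subset[-N,N]^t$ be convex, with $L_j(\Omega)\subset[1,N]$ for all $j$. Then the number of integer points $z\in\Omega$ with $P^+(L_jz)\le N^{1/u}$ for all $j$ is $\rho(u)^s\operatorname{vol}(\Omega)+o(N^t)$.

## 3. An enveloping sieve

Among any three coefficients, two have the same sign. In proving Theorem 4 we may therefore assume that $f_1$ has the smallest $U^3$ norm and that $c_3c_4>0$.

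Take $\theta^2=-c_1c_2$, and define rational linear forms $L_1,L_2$ on $K$ by $z=c_1L_1(z)+\theta L_2(z)$. Put
$$F(z)=f_1(L_1z)f_2(L_2z),\qquad R(z)=c_1n-\operatorname{Nm}z.$$
Then
$$\Lambda_n(f_1,\dots,f_4)=\sum_{z\in\mathcal O}F(z)G(R(z)),\qquad G(m)=\sum_{c_1(c_3x_3^2+c_4x_4^2)=m}f_3(x_3)f_4(x_4).\tag{2}$$

Let $S^-$ be the set of primes $p\nmid6\Delta$ that are inert in the imaginary field $\mathbb Q(\sqrt{-c_3c_4})$, and let $S^+$ contain all other primes. Write $m^+$ for the largest divisor of $m$ in $\langle S^+\rangle$. We have $G(m)=0$ unless $0<|m|\ll N^2$. Counting ideals of norm $c_1c_3m$ in that field gives
$$|G(m)|\ll\tau(m^+)\,\mathbf 1[\text{no }p\in S^-\text{ has }p\,\|\,m].\tag{3}$$

For $p\in S^+$ let $\chi_{p^k}(z)=\mathbf 1[p^k\mid R(z)]$. For $p\in S^-$ let $\chi_p(z)=\mathbf 1[p\,\|\,R(z)]$, and let $\chi_{p^k}=0$ for $k\ge2$. Put
$$\kappa(p^k)=\mathbb E\chi_{p^k},\qquad\psi_{p^k}=\chi_{p^k}-\kappa(p^k).$$
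Extend $\chi_q,\psi_q,\kappa(q)$ multiplicatively in $q$. Then $|\psi_q|\le1$, and $\psi_q$ has period $q^2$.

A normalised Gauss sum of the norm form with reduced denominator $p^j$ is $O(p^{-j})$. Hence $p^k\mid R(z)$ has probability $O(kp^{-k})$, and $\kappa(p^k)\ll kp^{-k}$. For $p\nmid6\Delta$, counting points on a conic gives
$$\kappa(p)\le\frac2p,\qquad\kappa(p)=\frac1p\Big(1+\mathbf 1_{p\mid n}\Big(\frac{-c_1c_2}p\Big)\Big)+O(p^{-2}).$$
Thus the products $\Pi^\pm=\prod_{p\in S^\pm,\,p\le N}(1+\kappa(p))$ satisfy $\Pi^+/\Pi^-\asymp\mathfrak S$.

For a finite set $\mathcal P\subset S^+$, let $\mathbb P^*$ be the probability measure on $\prod_{p\in\mathcal P}\mathcal O_p$ with density proportional to $\prod_{p\in\mathcal P}(1+v_p(R(z)))$. Write $\mathbb E^*$ for its expectation.

**Lemma 5.** Let $N$ be large and $D=N^{1/200}$. There is a function $\nu\ge0$ on $\mathcal O$, depending on $z$ only through $\operatorname{Nm}z$, with the following properties.

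(a) $|G(R(z))|\ll\mathfrak S\,\nu(z)$.

(b) $\nu=\sum_{q\le D^3}a(q)\psi_q$, with $a(q)\ll q^{1/50}$.

(c) If $\mathcal P\subset S^+$ is a fixed finite set and $\phi:\mathcal O\to[0,1]$ has period in $\langle\mathcal P\rangle$, then $\mathbb E\nu\phi\ll\mathbb E^*\phi+o(1)$. The implied constant is independent of $\mathcal P$.

*Proof. The divisor function.* Let $\eta(d)=\min(1/100,\ 5000/\log P^+(d))$, with $\eta(1)=1/100$. Put $\gamma(d)=1$ for $d\le D^{1/4}$, and $\gamma(d)=D^{\eta(d)/8}$ otherwise. We claim that
$$\tau(m)\ll\sum_{d\mid m,\ d\le D}\gamma(d)\qquad(1\le m\le N^3).\tag{4}$$

List the prime factors of $m$ in increasing order, with multiplicity. Write $m=ab$, where $a$ is the longest initial product that is at most $D$. If $a\le\sqrt D$, every prime factor of $b$ exceeds $\sqrt D$, so $\tau(b)\ll1$ and (4) follows. Otherwise at least half of the divisors $d$ of $a$ exceed $D^{1/4}$. For each of them, every prime factor of $b$ is at least $P^+(d)$, so
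$$\tau(b)\ll\min\big(2^{3\log N/\log P^+(d)},\,D^{1/800}\big)\le\gamma(d).$$
This proves (4).

The definition also gives
$$\gamma(dq)\le d^{\eta(d)}\vartheta(q),\tag{5}$$
where $\vartheta(q)=1$ for $q\le D^{1/8}$ and $\vartheta(q)=q^{1/100}$ otherwise. Furthermore, for every finite $S\subset S^+$,
$$\sum_{d\in\langle S\rangle}d^{\eta(d)}\kappa(d)\ll\prod_{p\in S}(1+\kappa(p)).\tag{6}$$
To see this, put $s_p=\kappa(p)+p^{-3/2}$. For primes $l\le p$ we have $l^{\eta(p)}=1+O(\log l/\log p)$. By Mertens' estimate, the terms with $P^+(d)=p$ therefore contribute $\ll s_p\prod_{l\in S,\,l<p}(1+s_l)$. The sum over $p$ telescopes, proving (6).

Define
$$\nu^+=\sum_{d\le D,\ d\in\langle S^+\rangle}\gamma(d)\chi_d.$$
Substitute $\chi_{p^k}=\kappa(p^k)+\psi_{p^k}$. By (5) and (6), the coefficient of $\psi_q$ is $O(q^{1/100}\Pi^+)$.

*The inert primes.* With sums over $d\le D$ in $\langle S^-\rangle$, put
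$$H=\sum_d\mu^2(d)\prod_{p\mid d}\frac{\kappa(p)}{1-\kappa(p)},\qquad
\nu^-=\Big(\frac1H\sum_d\mu(d)\prod_{p\mid d}\frac{\psi_p}{1-\kappa(p)}\Big)^2.$$
Then $\nu^-=1$ wherever all $\chi_p$ with $p\in S^-$ vanish.

We have the usual Selberg sieve bound $H\gg\Pi^-$. Indeed, restrict to primes at most $D^c$, with $c>0$ small. The sum without the condition $d\le D$ is then $\gg\Pi^-$. Markov's inequality for $\log d$ shows that $d\le D$ carries at least half of it.

Expand the square using $\psi_p^2=\kappa(p)(1-\kappa(p))+(1-2\kappa(p))\psi_p$. Only $\psi_q$ with $q\le D^2$ occur, and their coefficients have modulus at most $H^{-1}\prod_{p\mid q}5$.

*Conclusion.* Put $\nu=\nu^+\nu^-/\mathfrak S$. Part (a) follows from (3) and (4), and (b) follows from the coefficient bounds.

For (c), the Chinese remainder theorem shows that $\nu^-$ is independent of $\nu^+\phi$, and $\mathbb E\nu^-\ll1/\Pi^-$. Separating the $\mathcal P$-part of $d$, and using (5) and (6), gives
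$$\mathbb E\nu^+\phi\ll\frac{\Pi^+}{\prod_{p\in\mathcal P}(1+\kappa(p))}\sum_{q\in\langle\mathcal P\rangle}\vartheta(q)\,\mathbb E\chi_q\phi.$$
The terms with $q>D^{1/8}$ contribute $o(1)$ to the last sum. Finally, $\sum_{q\in\langle\mathcal P\rangle}\chi_q=\prod_{p\in\mathcal P}(1+v_p(R))$, and this has mean $\asymp\prod_{p\in\mathcal P}(1+\kappa(p))$. ∎

By (1) and (b), for fixed bounded periodic $\phi$ and convex $\Omega$ of diameter $O(N)$,
$$\sum_{z\in\Omega\cap\mathcal O}\nu(z)\phi(z)=\operatorname{vol}(\Omega)\,\mathbb E\nu\phi+o(N^2),\qquad\mathbb E\nu\ll1.\tag{7}$$
With (2) and (a), this proves $\Lambda_n(1)\ll\mathfrak SN^2$.

**Lemma 6.** Let $L_1,\dots,L_4$ be fixed, pairwise independent rational linear forms on $K$, whose kernels are spanned by elements $v_j\in\mathcal O$ of nonzero norm. Let $\phi$ be a bounded function of fixed period. If $g_j:[N]\to\mathbb C$ satisfy $|g_j|\le1$ and $\|g_1\|_{U^3}=o(1)$, then
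$$\sum_{z\in\mathcal O}\nu(z)\phi(z)\prod_{j=1}^4g_j(L_jz)=o(N^2).$$

*Proof.* Constants here may depend on the forms. Every character of $\mathcal O$ is a product of linear phases in $L_1z$ and $L_2z$. These can be absorbed into $g_1,g_2$ without changing their $U^3$ norms. Fourier expansion thus reduces us to $\phi=1$. For the same reason, (A) shows that for fixed $w$ the terms $q\le w$ in Lemma 5(b) contribute $o(N^2)$.

Let $\nu'$ be the sum of the remaining terms, and let $\Sigma$ be its contribution. Choose a square $\Omega$ of side $O(N)$ containing the support of $\prod_j g_j(L_jz)$. Put $z_\omega=z+\sum_j\omega_jh_jv_j$. Applying Cauchy–Schwarz once in each direction $v_j$ eliminates the $g_j$ and gives
$$|\Sigma/N^2|^{16}\ll N^{-6}\sum_{z\in\mathcal O,\ h\in\mathbb Z^4}\ \prod_{\omega\in\{0,1\}^4}(\mathbf 1_\Omega\nu')(z_\omega).$$

Expand each $\nu'$ and apply (1) in dimension six. There are at most $D^{48}$ terms, each with coefficient $O(D)$ and period at most $D^{96}$. The total error is $O(D^{145}/N)=o(1)$. For $q>w$ we have $a(q)\ll w^{-1/100}q^{3/100}$, so the main term is
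$$\ll w^{-16/100}\prod_p\ \sum_{(k_\omega)\ge0}p^{\frac3{100}\sum_\omega k_\omega}\Big|\mathbb E_{z,h}\prod_\omega\psi_{p^{k_\omega}}(z_\omega)\Big|.$$

The expectation vanishes if exactly one $k_\omega$ is nonzero. Suppose at least two are nonzero. Let $k=k_\omega$ be the largest, choose $\omega'\ne\omega$ with $k_{\omega'}>0$, and choose $j$ with $\omega_j\ne\omega'_j$. Given $z_\omega$ and all $h_i$ with $i\ne j$, the value $R(z_{\omega'})$ is a quadratic polynomial in $h_j$ with leading coefficient $-\operatorname{Nm}v_j$. It is divisible by $p$ with probability $O(1/p)$. Hence the expectation is $\ll p^{-1}\mathbb E|\psi_{p^k}|\ll kp^{-k-1}$.

Each Euler factor is therefore
$$1+O\Big(\sum_{k\ge1}(k+1)^{17}p^{0.48k-k-1}\Big)=1+O(p^{-3/2}).$$
It follows that $\limsup|\Sigma|/N^2\ll w^{-1/100}$. Let $w\to\infty$. ∎

## 4. Smoothing: proofs of Theorems 4 and 3

We shall choose a finite set $\mathcal P\subset S^+$ of primes not dividing $6\Delta$, and elements $\pi_p\in\mathcal O$ of norm $p$. Put
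$$\ell_p=\log|\pi_p/\bar\pi_p|\ge0,\qquad \mathcal P(z)=\{p\in\mathcal P:\ p\,\|\operatorname{Nm}z\}.$$
Given $k_0$ and $T$, call $z$ *good* if $|\mathcal P(z)|\ge k_0$ and $\sum_{p\in\mathcal P(z)}\ell_p\le T$.

**Lemma 7.** Under the hypotheses of Theorem 4, for each $\varepsilon>0$ these data can be chosen, independently of $n$, so that $(1+T)2^{-k_0}\le\varepsilon$ and $\mathbb P^*(z\text{ is good})\ge1-\varepsilon$.

*Proof.* The events $p\,\|\operatorname{Nm}z$ are independent under $\mathbb P^*$. Their Haar probabilities are $2p^{-1}(1-1/p)^2$. Since $\mathbb Ev_p(R)\ll1/p$, their $\mathbb P^*$-probabilities are $\asymp1/p$.

Suppose $K$ is a field. The primes that split completely in both its narrow Hilbert class field and $\mathbb Q(\sqrt{-c_3c_4})$ have divergent reciprocal sum. Each is the norm of some $\pi_p$. Multiplying by a unit of norm one, we may assume $\ell_p\ll1$. Choose $\mathcal P$ among these primes with $s=\sum_{p\in\mathcal P}1/p$ large. By the inequalities of Chebyshev and Markov, we may take $k_0=cs$ and $T=s^2$, for a small constant $c>0$.

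Suppose $K$ is split. Then $n=0$, so the $\mathbb P^*$-probabilities are $4/p+O(p^{-2})$. Take all $p\le w$ in $S^+$ not dividing $6\Delta$, with $\pi_p=(p,1)$ and $\ell_p=\log p$. The mean of $|\mathcal P(z)|$ is $2\log\log w+O(1)$, and the mean of $\sum_{p\in\mathcal P(z)}\ell_p$ is $O(\log w)$. For large $w$ we may take $k_0=1.9\log\log w$ and $T=(\log w)^{1.1}$, because $1.9\log2>1.3$. ∎

**Proof of Theorem 4.** It suffices to show that (2) is $o(\mathfrak SN^2)$ along any sequence with $N\to\infty$ and $\|f_1\|_{U^3}\to0$. Fix $\varepsilon\in(0,1)$ and the data of Lemma 7. By Lemma 5 and (7), the points that are not good contribute $O(\varepsilon\mathfrak SN^2)$.

For $p\in\mathcal P(z)$, exactly one of $\pi_p,\bar\pi_p$ divides $z$. Replacing this factor by its conjugate preserves the norm. These operations are commuting involutions. They partition $\mathcal O$ into classes, and the class of $z$ has $2^{|\mathcal P(z)|}$ elements. Goodness, $G(R(z))$ and $\nu(z)$ are constant on each class. In particular, averaging $F$ over classes does not change (2).

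Summing over the good classes $C$ that meet the support of $F$, we bound the remaining contribution by
$$\ll\mathfrak S\sum_C\nu(C)\Big|\sum_{z\in C}F(z)\Big|
\le\mathfrak S\Big(\sum_C\nu(C)\Big)^{1/2}\Big(\sum_C\nu(C)\Big|\sum_{z\in C}F(z)\Big|^2\Big)^{1/2},\tag{8}$$
where $\nu(C)$ is the common value of $\nu$ on $C$.

Every point of these classes has the form $\xi z$, with $|z|\ll N$, $\operatorname{Nm}\xi=1$ and $|\xi|\le e^T$. Such points lie in $O(1+T)$ convex sets, each of area $O(N^2)$. If $K$ is imaginary, one disc suffices. Otherwise use rectangles with sides $O(e^jN)$ and $O(e^{-j}N)$ in the two real embeddings, for $|j|\le T+1$. By (7),
$$\sum_C\nu(C)\ll2^{-k_0}(1+T)N^2\le\varepsilon N^2.$$

Extend the last sum in (8) to all classes and expand the square. The diagonal is $\sum_z\nu(z)|F(z)|^2\ll N^2$. The rest is a finite sum of expressions
$$\sum_z\nu(z)\phi_\xi(z)F(z)\overline{F(\xi z)},\qquad\xi=\prod_{p\in\mathcal P}(\pi_p/\bar\pi_p)^{b_p}.$$
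Here the $b_p\in\{0,\pm1\}$ are not all zero, and $\phi_\xi$ is the periodic indicator that the corresponding replacements are allowed.

The forms $L_1(z),L_2(z),L_1(\xi z),L_2(\xi z)$ have kernels spanned by $\theta,1,\bar\xi\theta,\bar\xi$. These elements have nonzero norm. They are pairwise non-proportional over $\mathbb Q$, since the prime factorisation of $\xi$ shows that $\xi\ne\pm\bar\xi$. By Lemma 6, each expression is $o(N^2)$.

Thus (2) is $O(\sqrt\varepsilon\,\mathfrak SN^2)$ for large $N$, with a constant depending only on $Q$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

**Proof of Theorem 3.** Let $f$ be the indicator of $\{x\in[N]:P^+(x)\le N^{1/u}\}$. Expanding the norm and applying (E) to each term gives $\|f-\rho(u)\mathbf 1_{[N]}\|_{U^3}=o(1)$. Here $\mathfrak S\ll\sigma(n)/n$, so Theorem 4 gives
$$\Lambda_n(f)=\rho(u)^4\Lambda_n(1)+o(\sigma(n)).$$
By Jacobi's formula there are $8\sigma(n)$ representations in $\mathbb Z^4$, and $O(n^{2/3})$ of them have a zero coordinate. Hence $\Lambda_n(1)\sim\sigma(n)/2$.

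For general $n$, write $n=4^an'$ with $4\nmid n'$. Apply the asymptotic formula if $n'$ is large and Lagrange's theorem otherwise, and multiply the variables by $2^a$. ∎

## 5. A family of solutions

From now on $n=0$. Fix a nonempty set $I$ with $\sum_{i\in I}c_i=0$, taking $I=\{1,2,3,4\}$ for Theorem 2. Necessarily $|I|\ge2$. Let $\mathbf e\in\{0,1\}^4$ be the indicator vector of $I$, so that $Q(\mathbf e)=0$. We now let $K$ be the quadratic algebra with $\theta^2=\Delta$.

Splitting off a hyperbolic plane containing $\mathbf e$ gives rational coordinates $(u,v,z)\in\mathbb Q^2\times K$ in which
$$Q(u\mathbf e+v\mathbf e'+\iota z)=c_0(uv-\operatorname{Nm}z).$$
After multiplying $\iota$ by an integer and $\mathbf e'$ by its square, we may assume that $\mathbf e'$ and $\iota(\mathcal O)$ are integral. For $\mathbf m=(m_1,m_2)\in\mathcal O^2\cong\mathbb Z^4$, put
$$\mathbf x(\mathbf m)=(\operatorname{Nm}m_1)\mathbf e+(\operatorname{Nm}m_2)\mathbf e'+\iota(\bar m_1m_2).$$
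Its coordinates $x_i(\mathbf m)$ are integral quadratic forms, and $Q(\mathbf x(\mathbf m))=0$.

Over $\mathbb R$, this map is a submersion from $\{\operatorname{Nm}m_1>0\}$ onto $\{Q=0,\ u>0\}$. Consequently the polynomials $x_1,\dots,x_4$ are linearly independent, and so are $x_1^2,x_2^2,x_3^2$.

**Lemma 8.** Let $w$ be large and let $\mathbf m$ be Haar-random in $\prod_{p>w}\mathcal O_p^2$.

(a) The law of each $x_i(\mathbf m)$ is within $O(1/w)$ of Haar measure in total variation.

(b) If $|I|=2$, say $I=\{1,2\}$, then $\mathbb E\,\phi(x_3)\phi'(x_4)=\int\phi\int\phi'+O(1/w)$ for all measurable $\phi,\phi'$ with values in $[0,1]$.

*Proof.* Work at one large prime $p$. The $\mathbf m$ with $\mathbf x(\mathbf m)\not\equiv0\pmod p$ have measure $1-O(p^{-2})$. Modulo $p$ they map onto the nonzero points of $Q=0$, with fibres of equal size and derivative of rank three. Indeed, in the coordinates above the map is $(m_i)\mapsto(\bar m_im_j)$. It is equivariant under $\mathrm{GL}_2(\mathcal O/p\mathcal O)$, which acts transitively on both sets, and its rank at $(1,0)$ is three.

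At a nonzero point $x$, the tangent space is $\{y:\sum c_ix_iy_i=0\}$. It projects onto each single coordinate. It also projects onto the last two coordinates unless $x_1=x_2=0$, an event of probability $O(p^{-2})$. By Hensel's lemma, up to $O(p^{-2})$ in total variation, the laws in question are uniform within residue classes modulo $p$.

The cone has $p^3+O(p^2)$ nonzero points modulo $p$. Exactly $p^2-1$ have $x_i=0$, and by scaling all nonzero values of $x_i$ occur equally often. So the law of $x_i$ is within $O(p^{-2})$ of Haar measure. Summing over $p>w$ proves (a).

In (b) we have $c_1=-c_2$. Given $(x_3,x_4)$, the number of nonzero pairs $(x_1,x_2)$ completing a solution is
$$(p-1)\big(1+\mathbf 1[c_3x_3^2+c_4x_4^2=0]\big).$$
The zero set in this formula is either the origin or two lines, each with uniform marginals. Up to $O(p^{-2})$, the law of $(x_3,x_4)$ is thus a mixture of Haar measure and a measure with Haar marginals, the latter having weight $O(1/p)$.

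The Markov operator of this mixture on $L^2(\mathbb Z_p)$ fixes constants, preserves their orthogonal complement, and has norm $O(1/p)$ on that complement. The tensor product over $p>w$ therefore has norm $O(1/w)$ on functions of mean zero. This proves (b). ∎

A nonconstant polynomial pushes Haar measure on $\mathbb Z_p^4$ to an absolutely continuous measure, since it is a submersion almost everywhere. Letting $w\to\infty$ in (a), we see that $kx_i(\mathbf m)$ has an absolutely continuous law on $\widehat{\mathbb Z}$, for each $k\in\mathbb N$ and Haar-random $\mathbf m\in\widehat{\mathcal O}^2$.

Put $W_w=\prod_{p\le w}p^w$, and write $|E|$ for Haar measure.

**Lemma 9.** Let $E,E'\subset\widehat{\mathbb Z}$ be measurable, with $|E|>0$. If $|I|<4$, suppose that $E'$ has relative measure at least $\delta>0$ in $W_w\widehat{\mathbb Z}$ for infinitely many $w$. Then for some $k\in\mathbb N$, a set of $\mathbf m\in\widehat{\mathcal O}^2$ of positive measure satisfies
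$$kx_i(\mathbf m)\in E\quad(i\in I),\qquad kx_j(\mathbf m)\in E'\quad(j\notin I).$$

*Proof.* If $|I|=4$, take $E'=\widehat{\mathbb Z}$ and $\delta=1$. Let $\ell$ be the derivative of $\mathbf x$ at $(1,0)$. Its rational image is $\{y:\sum_{i\in I}c_iy_i=0\}$. Hence there is an integer $M\ge1$ such that $\ell_J(\mathbb Z^4)\supset M\mathbb Z^J$ for every set $J$ of coordinates not containing $I$. Fix $\varepsilon>0$ small in terms of $M$ and $\delta$, and take a large $w$ as in the hypothesis.

*Choice of $k$.* By martingale convergence, the classes modulo $W_w/M$ in which $E$ has relative measure above $1-\varepsilon$ have total measure tending to $|E|$. The set of $y$ with $v_p(y)>w/2$ for some $p$ has measure tending to zero. We can therefore choose such a class $b$ with $v_p(b)\le w/2$ for all $p\le w$. Put
$$d=\gcd(b,W_w/M),\qquad W=W_w/(Md).$$
Then $\gcd(b/d,W)=1$, and $pM\mid W$ for every $p\le w$.

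The functions $p\mathbf 1_{p\widehat{\mathbb Z}}-1$ are orthogonal. For every measurable $S$, Bessel's inequality gives
$$\sum_p\frac1p\big(p\,|S\cap p\widehat{\mathbb Z}|-|S|\big)^2\le1.$$
Apply this to $E\cap(b+dW\widehat{\mathbb Z})$ and $E'\cap W_w\widehat{\mathbb Z}$. The primes $l\equiv b/d\pmod W$ have divergent reciprocal sum. So for one of them, restricting to multiples of $l$ changes both relative measures by less than $\varepsilon$. Put $k=dl$. Then $E$ has relative measure at least $1-2\varepsilon$ in $k(1+W\widehat{\mathbb Z})$, and $E'$ has relative measure at least $\delta/2$ in $kMW\widehat{\mathbb Z}$.

*The probability.* Condition on $\mathbf m=(1,0)+W\mathbf m'$. Then $\mathbf x(\mathbf m)=\mathbf e+W\mathbf y$, where $\mathbf y=\ell(\mathbf m')+W\mathbf x(\mathbf m')$.

For $p\le w$ and $J\not\supset I$, we can write $\mathbf y_J=\ell_J(\mathbf m'+p\,h(\mathbf m'))$ with $h$ an integral polynomial map. The map $\mathbf m'\mapsto\mathbf m'+p\,h(\mathbf m')$ is an isometric bijection of $\mathbb Z_p^4$. Thus $\mathbf y_J$ is uniformly distributed on a subgroup of $\mathbb Z_p^J$ containing $M\mathbb Z_p^J$.

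Combine this with Lemma 8 at the primes $p>w$. Taking $J=\{i\}$ gives
$$\mathbb P(kx_i\notin E)\le2M\varepsilon+O(1/w)\qquad(i\in I).$$
Taking $J$ to be the complement of $I$, which has at most two elements, gives
$$\mathbb P(kx_j\in E'\text{ for all }j\notin I)\ge(\delta/2M)^2-O(1/w).$$
For small $\varepsilon$ and large $w$, a union bound finishes the proof. ∎

Fix $k\in\mathbb N$ and a closed cube $\mathcal B\subset(K\otimes\mathbb R)^2=\mathbb R^4$ on which $\operatorname{Nm}m_1>0$ and $k\mathbf x(\mathbf m)\in(0,1)^4$. If $K$ is a field, let $\mathcal M_N=\mathcal O^2\cap\sqrt N\mathcal B$.

If $K$ is split, use the coordinates of $\mathcal O=\mathbb Z\times\mathbb Z$. Let $\mathcal M_N$ consist of the lattice points in the boxes $(C^j,C^{-j})\sqrt N\mathcal B$, for integers $j$ with $1\le C^j\le N^{1/4}$. Here $C=C(\mathcal B)$ is large enough to make the boxes disjoint.

In both cases $|\mathcal M_N|\asymp_{\mathcal B}N^2\mathcal L$, and $k\mathbf x(\mathcal M_N)\subset[N]^4$.

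**Lemma 10.** For large $N$ and every $g:[N]\to[0,1]$,
$$\frac{\Lambda_0(g)}{N^2\mathcal L}\gg_{k,\mathcal B}\Big(\mathbb E_{\mathbf m\in\mathcal M_N}\prod_ig(kx_i(\mathbf m))\Big)^2.$$

*Proof.* By Cauchy–Schwarz, it suffices to show that $O(|\mathcal M_N|)$ pairs in $\mathcal M_N^2$ satisfy $\mathbf x(\mathbf m)=\mathbf x(\mathbf m')$. This equation forces $\mathbf m'=\xi\mathbf m$ with $\operatorname{Nm}\xi=1$.

Let $\mathfrak d=(m_1,m_2)$. Then $\xi\mathfrak d$ is an integral ideal of the same norm, so it has at most $\tau(\operatorname{Nm}\mathfrak d)$ possible values. Each value allows $O(1)$ choices of $\xi$. In the field case this is because $\xi$ lies in a fixed compact set of invertible elements; in the split case there are only four units.

The number of $\mathbf m\in\mathcal M_N$ with $m_1,m_2\in\mathfrak d$ is $O(|\mathcal M_N|/(\operatorname{Nm}\mathfrak d)^2)$. In the field case, use that nonzero elements of $\mathfrak d$ have size at least $(\operatorname{Nm}\mathfrak d)^{1/2}$ and that $m_1\ne0$. In the split case, count multiples in each coordinate, noting that both coordinates of $m_1$ are nonzero. Finally, $\sum_{\mathfrak d}\tau(\operatorname{Nm}\mathfrak d)/(\operatorname{Nm}\mathfrak d)^2$ converges. ∎

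## 6. Counting with nilsequences

Fix a nonprincipal ultrafilter on the values of $N$. Limits in $N$ are now taken along it, and statements about sequences need hold only on a set in it. Uniformly bounded sequences $f=(f_N:[N]\to\mathbb R)$, with
$$\langle f,g\rangle=\lim_N\mathbb E_{x\in[N]}f_N(x)g_N(x),$$
give a Hilbert space $\mathcal H$ after quotienting and completion.

Let $\mathcal N$ be the space of sequences $g_N(x)=\Phi(\exp(xa_N)\Gamma)$. Here $G/\Gamma$ has step at most two, $\Phi$ is real and continuous, and only $a_N\in\mathfrak g$ depends on $N$.

Let $\mathcal R_j$ be the $\mathbb Q$-vector space of real sequences $\alpha_N$ such that $\|q\alpha_N\|_{\mathbb R/\mathbb Z}=O(N^{-j})$ for some fixed $q\in\mathbb N$. Fix a complement $\mathcal V$ of $\mathcal R_2$ in the space of all real sequences.

**Lemma 11.** Every $g\in\mathcal N$ can be written, uniformly for $x\in[N]$, as
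$$g_N(x)=\Psi\big(x/N,\ x\bmod q,\ \boldsymbol\alpha_Nx^2\bmod1,\ \exp(xb_N)\Gamma'\big)+o(1).$$
Here $q$ and the continuous function $\Psi$ are fixed, and $\boldsymbol\alpha$ is a finite linearly independent tuple in $\mathcal V$. The group $G'$ is free nilpotent of step two on generators $\exp E_1,\dots,\exp E_d$, these generate its lattice $\Gamma'$, and $b_N=\sum\beta_{i,N}E_i$ with the $\beta_i$ linearly independent modulo $\mathcal R_1$.

*Proof.* Take coordinates in a rational basis of $\mathfrak g$, and choose a basis modulo $\mathcal R_1$ for the span of the coordinates of $a_N$. This gives
$$a_N=s_N/N+\sum_i\beta_{i,N}X_i+r_N.$$
The $X_i$ are fixed and rational, $s_N$ is bounded, and $r_N$ is rational with bounded denominator.

Separating these three terms by the Baker–Campbell–Hausdorff formula produces a central factor $\exp(x^2a'_N)$, with $a'_N\in[\mathfrak g,\mathfrak g]$. Decompose its coordinates using $\mathcal R_2\oplus\mathcal V$:
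$$a'_N=s'_N/N^2+\sum_j\alpha_{j,N}Y_j+r'_N.$$
These terms are central and have the analogous properties. Thus $\exp(xa_N)\Gamma$ equals
$$\exp\Big(\frac xNs_N+\frac{x^2}{N^2}s'_N\Big)\exp\Big(x\sum_i\beta_{i,N}X_i\Big)\exp\Big(x^2\sum_j\alpha_{j,N}Y_j\Big)\exp(xr_N+x^2r'_N)\Gamma.$$

The last coset has bounded period in $x$ and lies in a fixed finite set of rational points. So we may assume that it is independent of $N$. The common stabiliser in $\Gamma$ of these points has finite index. After multiplying $X_i,Y_j$ by a suitable integer, and dividing $\beta_i,\alpha_j$ by it, we may assume that this stabiliser contains all $\exp X_i$ and $\exp Y_j$.

The homomorphism $G'\to G$ given by $E_i\mapsto X_i$ then maps $\Gamma'$ into the stabiliser. Replacing $s_N,s'_N$ by their limits gives the result. ∎

Given countably many elements of $\mathcal N$, let $V\subset\mathcal V$ be a countable subspace containing their tuples $\boldsymbol\alpha$. Let $Z=\operatorname{Hom}(V,\mathbb R/\mathbb Z)$. This is a compact metrisable group, and multiplication by any nonzero integer is an automorphism of it. Put
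$$X=[0,1]\times\widehat{\mathbb Z}\times Z,\qquad\varpi_N(x)=\big(x/N,\ x,\ (\alpha\mapsto\alpha_Nx^2)\big),$$
and give $X$ its product probability measure.

Apply (C) with $t=1$ on subintervals and residue classes. The quadratic coefficient rules out a character involving $V$, and the linear coefficient then rules out a character involving $\boldsymbol\beta$. Thus $\varpi_N(x)$ equidistributes in $X$, jointly with any orbit $\exp(xb_N)\Gamma'$ from Lemma 11.

We may therefore define a linear contraction $f\mapsto\tilde f$ from $\mathcal H$ to $L^2(X)$ by
$$\int_X\tilde f\phi=\langle f,\phi\circ\varpi\rangle\qquad(\phi\in C(X)).$$
It preserves constants, means and positivity. For each of our chosen $g$, joint equidistribution gives
$$\tilde g(t,y,\zeta)=\int_{G'/\Gamma'}\Psi(t,\ y\bmod q,\ \zeta(\boldsymbol\alpha),\ v)\,dv.\tag{9}$$

Let $\lambda_{k,\mathcal B}$ be the probability measure on $X^4$ formed as the product of:

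- the law of $k\mathbf x(\mathbf m)$ for uniform $\mathbf m\in\mathcal B$;
- the law of $k\mathbf x(\mathbf m)$ for uniform $\mathbf m\in\widehat{\mathcal O}^2$;
- Haar measure on $\{\zeta\in Z^4:\sum c_i\zeta_i=0\}$.

Its four marginals on $X$ are absolutely continuous. For the profinite factor, this was noted after Lemma 8.

**Lemma 12.** For each of the chosen $g\in\mathcal N$,
$$\lim_N\mathbb E_{\mathbf m\in\mathcal M_N}\prod_ig_N(kx_i(\mathbf m))=\int\tilde g^{\otimes4}\,d\lambda_{k,\mathcal B}.$$

*Proof.* Write $n_i=kx_i(\mathbf m)$. We claim that
$$\Big(\big(\exp(n_ib_N)\Gamma'\big)_{i\le4},\ \big(\boldsymbol\alpha_Nn_i^2/c_4\bmod1\big)_{i\le3}\Big)$$
equidistributes in the full product nilmanifold. We need this with $\mathcal B$ replaced by any fixed subcube, and with $\mathbf m$ in any fixed residue class. Composing with a horizontal character gives a polynomial
$$\sum_{i\le3}(\mathbf l_i\cdot\boldsymbol\alpha_N)\,n_i^2/c_4+\sum_{i\le4}(\mathbf h_i\cdot\boldsymbol\beta_N)\,n_i\tag{10}$$
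with integer vectors $\mathbf l_i,\mathbf h_i$.

Suppose $K$ is a field and equidistribution fails. The sides have length $\asymp\sqrt N$, so (C) gives a fixed nontrivial character for which the quartic coefficients of (10) lie in $\mathcal R_2$. (Translating and passing to a residue class change top-degree coefficients only by fixed rational factors.) Since $x_1^2,x_2^2,x_3^2$ are linearly independent, each $\mathbf l_i\cdot\boldsymbol\alpha$ lies in $\mathcal R_2$, so $\mathbf l_i=0$. Now (10) is quadratic, and its coefficients lie in $\mathcal R_1$. Independence of $x_1,\dots,x_4$ gives $\mathbf h_i=0$, a contradiction.

If $K$ is split, it suffices to treat an arbitrary choice of one box for each $N$. Write $\mathbf m=(\mathbf a,\mathbf a')\in\mathbb Z^2\times\mathbb Z^2$ according to the two factors of $K$. Then $\mathbf x$ is bilinear, and $\mathbf a,\mathbf a'$ range over squares of sides $A,A'\to\infty$ with $AA'\asymp N$.

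If equidistribution fails, apply (C) in $\mathbf a$. One fixed character works for a positive proportion of $\mathbf a'$. Apply (D) in $\mathbf a'$ to the coefficients of top degree in $\mathbf a$. The coefficients of (10) of bidegree $(2,2)$ lie in $\mathcal R_2$, so all $\mathbf l_i$ vanish. Those of bidegree $(1,1)$ then lie in $\mathcal R_1$, so all $\mathbf h_i$ vanish. This proves the claim.

Since $\sum c_in_i^2=0$, the three torus coordinates determine all four $\boldsymbol\alpha_Nn_i^2\bmod1$. Their limiting law is that of $(\zeta_i(\boldsymbol\alpha))_{i\le4}$ under Haar measure on $\sum c_i\zeta_i=0$. The lemma follows from Lemma 11 and (9). ∎

## 7. Proofs of Theorems 1 and 2

First we discard solutions with $x_i=x_j$ for some $i\ne j$. If $c_i+c_j\ne0$, the divisor bound gives $O(N^{3/2})$ of them. If $c_i+c_j=0$, there are $O(N^2)$, and there are none unless $\Delta$ is a square. In all cases there are $o(N^2\mathcal L)$.

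Suppose that one of the theorems fails along a sequence of $N$, and choose the ultrafilter on that sequence. Let $f_1,\dots,f_r$ be the indicator sequences of the colour classes. For Theorem 2, let $r=1$ and $f_1=\mathbf 1_A$. Then
$$\lim_N\frac{\Lambda_0(f_s)}{N^2\mathcal L}=0\qquad(1\le s\le r).$$

**Step 1: passing to $X$.** Let $f_s^*$ be the orthogonal projection of $f_s$ onto the closure of $\mathcal N$. Choose $g_s^{(j)}\in\mathcal N$ converging to $f_s^*$. We may assume $0\le g_s^{(j)}\le1$, because truncation preserves $\mathcal N$ and does not increase the distance to $f_s$.

Along the ultrafilter, the nilsequences supplied by (B) may be replaced by elements of $\mathcal N$. To do so, absorb the base point by conjugating by a bounded element, and apply Arzelà–Ascoli to the functions $\Phi$. Since $f_s-f_s^*$ is orthogonal to $\mathcal N$, it follows that
$$\lim_{j\to\infty}\lim_N\|f_s-g_s^{(j)}\|_{U^3}=0.$$
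Theorem 4 now gives $\lim_j\lim_N\Lambda_0(g_s^{(j)})/(N^2\mathcal L)=0$.

Construct $X$ from all the $g_s^{(j)}$. Let $F_s:X\to[0,1]$ be a Borel representative of $\widetilde{f_s^*}=\lim_j\tilde g_s^{(j)}$. Lemmas 10 and 12, and absolute continuity of the marginals, show that
$$\int F_s^{\otimes4}\,d\lambda_{k,\mathcal B}=0\qquad\text{for all }s,k,\mathcal B.\tag{11}$$
For Theorem 1, linearity gives $\sum_sF_s=1$ almost everywhere. For Theorem 2 we have $\int F_1\ge\delta$. We shall contradict (11).

**Step 2: choosing the profinite coordinates.** Let $Y=\mathbb R\times Z$. For $y\in\widehat{\mathbb Z}$ put
$$A_{s,y}=\{(t^2,\zeta)\in Y:\ 0<t<1,\ F_s(t,y,\zeta)>0\}.$$

For Theorem 1, let $E'_s$ be the set of $y$ such that $A_{s,y}$ meets every neighbourhood of $0$ in positive measure. These measurable sets cover $\widehat{\mathbb Z}$ up to a null set. Fix $s$ such that $E'=E'_s$ has relative measure at least $1/r$ in $W_w\widehat{\mathbb Z}$ for infinitely many $w$.

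For Theorem 2, take $s=1$ and $E'=\{y:|A_{1,y}|>0\}$. In both cases $|E'|>0$. We now drop the subscript $s$.

Some countable family of compact sets is dense in the measure algebra of $(0,1)\times Z$. Hence there are a compact set $B\subset(0,1)\times Z$ and a set $E\subset E'$, both of positive measure, such that
$$|B\setminus A_y|<|B|/5\qquad(y\in E).\tag{12}$$
By Lemma 9, there is $k$ such that, with positive probability, $\mathbf y=k\mathbf x(\mathbf m)\in\widehat{\mathbb Z}^4$ has $y_i\in E$ for $i\in I$ and $y_j\in E'$ for $j\notin I$. Fix any such $\mathbf y$.

**Step 3: the remaining coordinates.** Let $H=\{h\in Y^4:\sum c_ih_i=0\}$. Any three coordinates identify $H$ with $Y^3$, and $v\mathbf e\in H$ for every $v\in Y$. For $h\in\prod_iA_{y_i}$, let $t(h)\in(0,1)^4$ be the vector of square roots of its real coordinates. Recall that $u$ is the coordinate along $\mathbf e$ from Section 5. We claim that
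$$H_{\mathbf y}=\Big\{h\in H\cap\prod_iA_{y_i}:\ u(t(h))>0\Big\}$$
has positive Haar measure in $H$.

By the definition of $E'$, each neighbourhood of $0$ in $H$ contains a set of positive measure on which $h_j\in A_{y_j}$ for all $j\notin I$. Take such an $h$ in a sufficiently small neighbourhood. By (12) and continuity of translation in $L^1(Y)$, a set of $v\in B$ of positive measure satisfies $v+h_i\in A_{y_i}$ for all $i\in I$.

For these $v$, the vector $t(h+v\mathbf e)$ is close to a positive multiple of $\mathbf e$. That multiple is bounded away from zero because $B$ is compact. Hence $h+v\mathbf e\in H_{\mathbf y}$. Fubini's theorem and translation invariance now prove the claim.

Taking square roots identifies the measure class on the real part of $H$ with surface measure on $\{t\in(0,1)^4:Q(t)=0\}$. The map $k\mathbf x$ is a submersion onto the part where $u>0$, and countably many admissible cubes $\mathcal B$ cover the preimage of that part. The claim holds for a set of $\mathbf y$ of positive probability, so $\int F^{\otimes4}d\lambda_{k,\mathcal B}>0$ for some $\mathcal B$. This contradicts (11) and proves both theorems. ∎

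## References

[BBD] V. Blomer, J. Brüdern, R. Dietmann, *Sums of smooth squares*, Compos. Math. 145 (2009).

[BP] T. Browning, S. Prendiville, *A transference approach to a Roth-type theorem in the squares*, IMRN (2017).

[CLP] S. Chow, S. Lindqvist, S. Prendiville, *Rado's criterion over squares and higher powers*, J. Eur. Math. Soc. 23 (2021).

[CPV] S. Chow, S. Prendiville, S. Vazquez, *Arithmetic regularity as an alternative to transference*, arXiv:2606.02312.

[Er] P. Erdős, *On the sum $\sum d(f(k))$*, J. London Math. Soc. 27 (1952).

[FH] N. Frantzikinakis, B. Host, *Higher order Fourier analysis of multiplicative functions and applications*, J. Amer. Math. Soc. 30 (2017).

[FKM] N. Frantzikinakis, O. Klurman, J. Moreira, *Partition regularity of Pythagorean pairs*, Forum Math. Pi 13 (2025).

[GT1] B. Green, T. Tao, *Restriction theory of the Selberg sieve, with applications*, J. Théor. Nombres Bordeaux 18 (2006).

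[GT2] B. Green, T. Tao, *An inverse theorem for the Gowers $U^3(G)$ norm*, Proc. Edinb. Math. Soc. 51 (2008).

[GT3] B. Green, T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010).

[GT4] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012); erratum, arXiv:1311.6170.

[Ha] G. Harcos, *On sums of four smooth squares*, J. Number Theory 77 (1999).

[HR] H. A. Helfgott, A. de Roton, *Improving Roth's theorem in the primes*, IMRN (2011).

[La] A. Lachand, *On the representation of friable integers by linear forms*, Acta Arith. 181 (2017).

[Le] H. Lefmann, *On partition regular systems of equations*, J. Combin. Theory Ser. A 58 (1991).

[LMM] J. Leng, R. McNamara, A. Mountakis, *Monochromatic almost-Pythagorean quadruples*, arXiv:2610.04078.

[Ma] L. Matthiesen, *Linear correlations amongst numbers represented by positive definite binary quadratic forms*, Acta Arith. 154 (2012).

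[Pr] S. Prendiville, *Counting monochromatic solutions to diagonal Diophantine equations*, Discrete Anal. (2021).

[Ra] O. Ramaré, *On Šnirel'man's constant*, Ann. Scuola Norm. Sup. Pisa 22 (1995).
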